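# Tight locality bounds for dominating sets, covering programs and spanners

Claude

*Autonomous unpublished manuscript*

**Abstract.** How well can a network approximate a covering problem in $r$ rounds? For minimum dominating set and for covering and packing linear programs, the work of Kuhn, Moscibroda and Wattenhofer left two gaps. In terms of the number of nodes, the best ratio lies roughly between $n^{1/r^2}$ and $n^{1/r}$. In terms of the maximum degree, it lies roughly between $\Delta^{1/r}$ and $\Delta^{1/\sqrt r}$. We close both gaps by proving that the upper bounds are right. We also prove that, for every fixed $k\ge2$, an $\alpha$-approximation of the undirected unweighted minimum $k$-spanner takes $\Theta(\log n/\log\alpha)$ rounds. This answers a question of Censor-Hillel and Dory. All lower bounds hold for randomized and quantum algorithms with unbounded messages and computation.

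## 1. Introduction

### Previous results

**Dominating sets and linear programs.** Kuhn, Moscibroda and Wattenhofer [11] (see also [3]) proved that $r$-round LOCAL algorithms for minimum dominating set (MDS), and for covering and packing LPs, have ratio at least
$$n^{\Omega(1/r^2)}/r\qquad\text{and}\qquad\Delta^{\Omega(1/r)}/r .$$
The known algorithms are as follows.

- The LPs admit ratio $n^{O(1/r)}$ in $r$ rounds [11].
- MDS admits expected ratio $O(m\Delta^{2/m}\log\Delta)$ in $O(m^2)$ rounds, for any $m$ (Kuhn and Wattenhofer [12]).
- In $O(\log^2\Delta)$ rounds one gets a constant ratio for LPs with 0/1 coefficients, and ratio $O(\log\Delta)$ for MDS [10].

Logarithmic lower bounds are known for integral MDS at small ratios. Chang and Li [2] proved $\Omega(\log n/\varepsilon)$ for ratio $1+\varepsilon$. Fleming, Hopkins and Yoshida [7] proved $\Omega_{\varepsilon,\Delta}(\log n)$ for ratio $(1-\varepsilon)\ln\Delta$ at large constant degree. Constant-degree instances cannot give such bounds for the LP, or for ratios above $(1+\varepsilon)\ln\Delta$, because these tasks then take constant time.

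Khoury and Schild [8] recently proved an $\Omega(\log n/\log\log n)$ bound for maximal independent set. That result concerns symmetry breaking rather than approximation.

**Spanners.** A $k$-spanner is a subgraph in which the endpoints of every original edge are at distance at most $k$. Censor-Hillel and Dory [1] transferred the bounds of [11] to *weighted* 2-spanners. They asked for the trade-off between time and approximation ratio, and in particular for a lower bound in the *undirected unweighted* case. An $\Omega_\alpha(\log n)$ bound for *directed* 3-spanners at every constant ratio $\alpha$ appears in [7].

### New results

**Theorem 1.** For each problem below there is $c>0$ such that, for large $n$ and $2\le\alpha\le n^c$, the randomized LOCAL complexity of $\alpha$-approximation on networks with at most $n$ nodes is
$$\Theta\!\left(\frac{\log n}{\log\alpha}\right).$$

1. Minimum dominating set, integral or fractional.
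2. Covering LPs and packing LPs. The lower bound uses only 0/1 coefficients.
3. Minimum $k$-spanner in undirected unweighted graphs, for every fixed $k\ge2$.

**Theorem 2.** There is $c>0$ such that, for large $\Delta$ and $2\le\alpha\le\Delta^c$, the problems in items 1 and 2 require
$$\Omega\!\left(\left(\frac{\log\Delta}{\log(\alpha\log\Delta)}\right)^{2}\right)$$
rounds for $\alpha$-approximation on networks of maximum degree at most $\Delta$. The hard networks have $\exp(O(\log^3\Delta))$ nodes.

For MDS with $\alpha\ge\log^3\Delta$, Theorem 2 matches the algorithm of [12] with $m=\lceil 8\log\Delta/\log\alpha\rceil$. Some special cases follow.

| Task | Previous lower bound | Round complexity now |
|---|---|---|
| LPs, constant ratio | $\Omega(\sqrt{\log n/\log\log n})$ | $\Theta(\log n)$ |
| MDS, ratio $\log n$ | $\Omega(\sqrt{\log n/\log\log n})$ | $\Theta(\log n/\log\log n)$ |
| MDS, ratio $\log^3\Delta$ | $\Omega(\log\Delta/\log\log\Delta)$ | $\Theta((\log\Delta/\log\log\Delta)^2)$ |
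| Undirected unweighted $k$-spanner, ratio $\log n$ | asked in [1] | $\Theta(\log n/\log\log n)$ |

In addition, the $O(\log^2\Delta)$ running time of [10] is optimal up to a factor $O((\log\log\Delta)^2)$. The $O(\log n)$ running time of the $O(\log n)$-approximation for 2-spanners of [4] (see [1]) is optimal up to a factor $O(\log\log n)$.

The contribution of this paper is the lower bounds. Sections 3 and 4 prove Theorem 1 with an algebraic construction. Section 5 proves Theorem 2 with an independent construction. The upper bounds are known or follow from standard methods.

## 2. Preliminaries

In the LOCAL model, nodes have distinct identifiers and exchange unbounded messages with their neighbours in synchronous rounds. They may know $n$ and $\Delta$. For spanners, an edge is selected if either endpoint outputs it.

The network of an LP is its variable–constraint incidence graph. Fractional MDS minimizes $\sum_v x_v$ subject to $x\ge0$ and $\sum_{u\in N[v]}x_u\ge1$ for all $v$. A graph can simulate the network of this LP with no overhead. So lower bounds for fractional MDS imply lower bounds for 0/1 covering LPs.

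For minimization, our lower bounds assume only that the output is **feasible with probability at least $1/2$ and has expected cost at most $\alpha\cdot\mathrm{OPT}$**. An algorithm that achieves ratio $\alpha-1$ with probability $1-1/n$ satisfies this, since selecting everything costs at most $n\cdot\mathrm{OPT}$. For packing, we assume that the output is feasible and has expected value at least $\mathrm{OPT}/\alpha$.

We always assign identifiers and port numbers uniformly at random. The *$t$-ball* of a vertex is the rooted subgraph induced by the vertices within distance $t$ of it. The $t$-ball of an edge is defined in the same way.

**Lemma 1.** If two vertices, or two edges, have isomorphic $(r+1)$-balls, then an $r$-round algorithm gives them the same expected output.

*Proof.* The output distribution is determined by the labelled view after $r$ rounds. The isomorphism shows that the two labelled views have the same distribution. ∎

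This is the only property of the model that our lower bounds use. They therefore also hold in the non-signaling model, which includes shared randomness and quantum communication.

**Fact 2.** For $d,g\ge3$ there is a connected $d$-regular bipartite graph with girth greater than $g$ and $d^{O(g)}$ vertices. It has a proper edge colouring with $d$ colours.

This follows from Erdős and Sachs [6] by taking a component of the bipartite double cover and applying König's edge-colouring theorem.

## 3. The lower bound in terms of $n$

We attach many sets to each vertex of a high-girth graph. One set per vertex is correct, and the correct sets form a cheap cover. The correct set is described by a long vector. The construction lets a node learn only a constant number of further coordinates of this vector per round.

The instances of [8] also blow up a high-girth skeleton, using random graphs and round elimination. Our argument uses exact local symmetries.

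### 3.1 The set system

Fix a prime $q\ge3$ and a number of rounds $r$. Put $R=r+3$ and $M=q^{2R}$. By Fact 2, take a $q$-regular bipartite graph $H=(V,E)$ with sides $V_0,V_1$, girth greater than $2R$, and $q^{O(R)}$ vertices. Fix a proper edge colouring $\chi:E\to\mathbb F_q$.

We use two vector spaces of size $M$.

- The space $\Lambda$ of *labels* consists of the tuples $\ell=(P_1,\dots,P_R)$ of polynomials of degree at most 1 over $\mathbb F_q$.
- The space $Z$ of *words* consists of the vectors $z=(z_0,\dots,z_{2R})$ over $\mathbb F_q$ with $z_0=0$.

Let $h\in V_s$ and let $a$ be an edge at $h$. The *reading* $L_{h,a}(\ell)$ is the vector indexed by the positions $s,\dots,2R-1+s$ in which, for $1\le i\le R$,

- position $2i-2+s$, a *value position* of $h$, holds $P_i(\chi(a))$;
- position $2i-1+s$, a *slope position* of $h$, holds the slope of $P_i$.

The map $L_{h,a}$ is a linear bijection. Also, $P_i=0$ exactly when both of its positions hold zero.

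The **sets** are the pairs $(h,\ell)\in V\times\Lambda$. The **elements** are the pairs $(a,z)\in E\times Z$. The set $(h,\ell)$ can cover $(a,z)$ only when $h\in a$. In that case, compare $L_{h,a}(\ell)$ with $z$ on the positions of $h$:

> $(h,\ell)$ covers $(a,z)$ if they do not differ, or if their first difference is at a slope position of $h$.

Let $I$ be the incidence graph of this system. Call the sets $(h,0)$ *zero sets* and the elements $(a,0)$ *critical*. These names are used only in the analysis and are not given to the algorithm.

**Lemma 3.** The zero sets cover all elements. Every other set covers at most one critical element.

*Proof.* A critical element is covered by the zero sets of both endpoints. Suppose $z\ne0$, and let $p\in\{1,\dots,2R\}$ be its first nonzero position. If $p$ is odd, it is a slope position of the endpoint in $V_0$. If $p$ is even, it is a slope position of the endpoint in $V_1$. The zero set of that endpoint covers $(a,z)$.

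Now let $\ell\ne0$ have first nonzero polynomial $P_i$. If $(h,\ell)$ covers $(a,0)$, then $P_i(\chi(a))=0$. Since $P_i$ has at most one root and $\chi$ is proper, this holds for at most one edge $a$ at $h$. ∎

### 3.2 Local symmetries

Let $\Lambda_0$ consist of the $q^2$ labels with $P_1=\dots=P_{R-1}=0$.

**Lemma 4.** Let $h_0\in V$ and $\sigma\in\Lambda_0$, and let $U$ be the $(R-1)$-ball of $h_0$ in $H$. There are labels $\sigma_h$ for the vertices of $U$, and words $\zeta_a\in Z$ for its edges, such that

- $\sigma_{h_0}=\sigma$, and
- $\zeta_a$ agrees with $L_{h,a}(\sigma_h)$ on the positions of $h$ whenever $h\in a$.

*Proof.* The ball $U$ is a tree. We work outward from $h_0$, maintaining that at depth $d$ the first $R-1-d$ polynomials of $\sigma_h$ vanish.

Let $h$ have depth $d\le R-2$, and put $i=R-1-d\ge1$. Let $a$ join $h$ to a child $h'$. Define $\zeta_a$ to be $L_{h,a}(\sigma_h)$, with zero in the one missing position. It vanishes at positions $0,\dots,2i-1$, so $\zeta_a\in Z$.

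Let $\sigma_{h'}$ be the unique label whose reading along $a$ agrees with $\zeta_a$. Its first $i-1$ polynomials occupy positions at most $2i-2$, so they vanish. ∎

Define the **shift** at $h_0$ by $\sigma$ as
$$(h,\ell)\mapsto(h,\ell+\sigma_h),\qquad(a,z)\mapsto(a,z+\zeta_a).$$
It preserves every difference $L_{h,a}(\ell)-z$. It is therefore an automorphism of the part of $I$ over $U$, and it sends $(h_0,0)$ to $(h_0,\sigma)$.

In each graph built from $I$ below, every vertex lies over a vertex or an edge of $H$. Adjacent vertices lie over equal objects, over an incident vertex and edge, or over adjacent vertices. Since $r+1=R-2$, the part over $U$ contains the $(r+1)$-ball of every vertex lying over $h_0$ or over an edge at $h_0$. So Lemma 1 applies to shifts.

**Lemma 5.** Suppose that numbers $x_{h,\ell},y_a\ge0$ satisfy

1. $x_{h,\sigma}=x_{h,0}$ for all $h\in V$ and $\sigma\in\Lambda_0$;
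2. $y_a+\sum_{(h,\ell)\text{ covers }(a,0)}x_{h,\ell}\ge\frac12$ for all $a\in E$.

Then $W:=\sum x_{h,\ell}+\sum y_a\ge q|V|/8$.

*Proof.* Condition 1 gives $q^2\sum_hx_{h,0}\le W$. Summing condition 2 over $E$ and using Lemma 3 gives
$$\frac{q|V|}{4}=\frac{|E|}{2}\le\sum_ay_a+\sum_{h,\ \ell\ne0}x_{h,\ell}+q\sum_hx_{h,0}\le W+\frac Wq\le2W.\qquad∎$$

### 3.3 Dominating sets

Start with $I$ and, for each $h$, make the sets $(h,\ell)$ a clique. The zero sets dominate this graph, so $\mathrm{OPT}\le|V|$.

Run an $r$-round algorithm, integral or fractional. Let $x_{h,\ell}$ be its expected output at $(h,\ell)$, and let $y_a$ be its expected output at $(a,0)$. Shifts preserve the cliques, so Lemma 1 gives condition 1 of Lemma 5. Feasibility at the critical elements gives condition 2. The ratio is therefore at least $q/8$.

### 3.4 Packing

Delete from $I$ the incidences in which the reading and the word do not differ at all. Shifts are still automorphisms. Consider the LP that maximizes the total weight of the elements, subject to each set containing weight at most 1.

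Zero sets now contain no critical element, and other sets contain at most one. Giving weight 1 to every critical element shows that $\mathrm{OPT}\ge|E|=q|V|/2$.

By the proof of Lemma 3, the zero sets still cover all noncritical elements. So these have total weight at most $|V|$ in any feasible solution.

For each edge $a$, shift at one of its endpoints by a nonzero $\sigma\in\Lambda_0$. This sends $(a,0)$ to the noncritical element $(a,\zeta_a)$. By Lemma 1, the expected total weight of the critical elements is also at most $|V|$. The ratio is therefore at least $q/4$.

## 4. Spanners and the proof of Theorem 1

The following constructions use many copies of an instance together with cheap hubs, as sequential hardness reductions for spanners do [5, 9]. Here the gadgets must also preserve locality.

### 4.1 Stretch 2

Put $N=3qM^2$. Over each $h\in V$ create

- *terminals* $u(h,g,i)$ for $g\in Z$, $i\in[N]$;
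- *centres* $w(h,g,j,\ell)$ for $g\in Z$, $j\in[N]$, $\ell\in\Lambda$;
- one *hub*.

There are three kinds of edges.

- **Demand edges** join $u(h,g,i)$ to $u(h',g',j)$ for all $hh'\in E$ and all $g,g',i,j$. Such an edge *represents* the element $(hh',g+g')$.
- **Choice edges** join $u(h,g,i)$ to $w(h,g,j,\ell)$ for all $h,g,i,j,\ell$. Such an edge *represents* the set $(h,\ell)$.
- **Fixed edges** join each hub to all terminals and centres over the same vertex. They also join $w(h,g,j,\ell)$ to $u(h',g',j)$ whenever $hh'\in E$ and $(h,\ell)$ covers $(hh',g+g')$.

Each set and each element is represented by exactly $MN^2$ edges. The number of fixed edges is at most $|V|M^2N(qM+2)\le|V|MN^2$.

Consider a demand edge $u(h,g,i)\,u(h',g',j)$ representing an element $e$. Since $H$ is triangle-free, the common neighbours of its endpoints are exactly
$$w(h,g,j,\ell)\text{ with }(h,\ell)\text{ covering }e,\qquad w(h',g',i,\ell)\text{ with }(h',\ell)\text{ covering }e.\tag{1}$$
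Each resulting two-edge path consists of a fixed edge and a choice edge representing the covering set.

**The optimum.** Take all fixed edges and all choice edges representing zero sets. The other choice edges are spanned through hubs. The demand edges are spanned by (1) and Lemma 3. Hence $\mathrm{OPT}\le2|V|MN^2$.

**An $r$-round algorithm.** Let $x_{h,\ell}$ be the expected fraction of selected edges among those representing $(h,\ell)$. Define $y_a$ in the same way for $(a,0)$.

A feasible output contains each demand edge or the choice edge of one of its paths in (1). As the demand edge ranges over the representatives of $(a,0)$, the corresponding choice edge for a fixed covering set ranges once over the representatives of that set. Averaging gives condition 2 of Lemma 5.

For condition 1, take a shift at $h_0$ by $\sigma$. Since $U$ is a tree, there are $\gamma_h\in Z$ with $\gamma_{h_0}=0$ and $\gamma_h+\gamma_{h'}=\zeta_{hh'}$ on every edge of $U$. Fix the hubs and map
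$$u(h,g,i)\mapsto u(h,g+\gamma_h,i),\qquad w(h,g,j,\ell)\mapsto w(h,g+\gamma_h,j,\ell+\sigma_h).$$
This is an automorphism of the part over $U$, because $g+g'$ changes by exactly $\zeta_{hh'}$. It maps the representatives of $(h_0,0)$ onto those of $(h_0,\sigma)$. Lemma 1 gives condition 1.

By Lemma 5, the expected output has at least $MN^2q|V|/8$ edges. The ratio is at least $q/16$.

### 4.2 Stretch $k\ge3$

Put $p=\lfloor(k-1)/2\rfloor$ and $p'=\lfloor k/2\rfloor$. Let $D=2k(|V(I)|+|E(I)|)$. Take a $D$-regular graph $\Gamma$ with girth greater than $k+1$ and $D^{O(k)}$ vertices. Build the following graph.

- For each $i\in V(\Gamma)$, take a copy of $I$ with every edge replaced by a path of length $p$. Write $(v,i)$ for the copy of $v\in V(I)$.
- For each $v\in V(I)$ and $ij\in E(\Gamma)$, add a *cross edge* $(v,i)(v,j)$. It represents $v$.
- For each set $S$, add a hub, joined to each $(S,i)$ by a separate path of length $p'$.

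By the choice of $D$, at most $|E(\Gamma)|$ edges are not cross edges.

**The optimum.** Take all non-cross edges and the cross edges representing zero sets. Cross edges representing sets are spanned through hubs, since $2p'\le k$. Cross edges representing elements are spanned through a covering zero set, since $2p+1\le k$. Hence $\mathrm{OPT}\le2|V||E(\Gamma)|$.

**Short paths.** Let $e$ be an element and let $ij\in E(\Gamma)$. Consider a simple path of length at most $k$ from $(e,i)$ to $(e,j)$.

The path avoids the hubs, since otherwise its length would be at least $2p+2p'=2k-2>k$. It therefore projects to a walk from $i$ to $j$ in $\Gamma$ of length at most $k$. By the girth of $\Gamma$, this walk uses the edge $ij$.

So the path contains some cross edge $(v,i)(v,j)$, and its length is at least $1+2p\cdot\mathrm{dist}_I(e,v)$. Since $1+4p>k$, either $v=e$ or $v$ is a set covering $e$.

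**An $r$-round algorithm.** Define $x_{h,\ell}$ and $y_a$ as expected fractions of selected representatives, as before. Averaging the previous observation over $ij$ gives condition 2 of Lemma 5. Applying a shift in all copies at once, and moving each hub with its set, gives condition 1. The ratio is again at least $q/16$.

### 4.3 Proof of Theorem 1

**Lower bounds.** Choose a prime $q$ with $16\alpha<q\le32\alpha$. Each construction above has at most $q^{C(r+3)}$ vertices, where $C$ depends only on the problem. On it, every $r$-round algorithm has ratio greater than $\alpha$.

An $r$-round $\alpha$-approximation for all networks with at most $n$ nodes therefore requires $q^{C(r+3)}>n$. For $\alpha\le n^c$ with $c$ small, this gives $r=\Omega(\log n/\log\alpha)$.

**Upper bounds.** For LPs, this is the result of [11] quoted in the introduction. For the other problems we use the exponential shifts of Miller, Peng and Xu [14], as applied to covering problems in [2].

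Take $k=1$ for domination. Locate every edge at one of its endpoints. Then everything that can serve a demand is located within distance $k$ of that demand.

Each vertex $u$ draws an exponential variable $\delta_u$ with rate $\lambda=(\ln\alpha)/(4k)$. Each vertex $v$ joins the cluster of the $u$ maximizing $\delta_u-d(u,v)$. Each cluster serves its own demands optimally. The output is the coordinatewise maximum of these solutions.

Fix an optimal solution. A cluster pays at most the cost of the part of this solution within distance $k$ of it. If $w$ is within distance $k$ of the cluster of $u$, then
$$\delta_u-d(u,w)\ge\max_{u'\ne u}\bigl(\delta_{u'}-d(u',w)\bigr)-2k.$$
For every real $x$ we have $\Pr[\delta_u\ge x-2k]\le e^{2k\lambda}\Pr[\delta_u\ge x]$. So the displayed event has probability at most $\sqrt\alpha\cdot\Pr[w\text{ joins }u]$. Summing over $u$ bounds the expected cost by $\sqrt\alpha\cdot\mathrm{OPT}$.

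Finally, cap each $\delta_u$ at $3(\ln n)/\lambda$ and break ties by identifier. The output is still always feasible, and it changes with probability at most $n^{-2}$. The expected ratio is at most $\sqrt\alpha+1/n\le\alpha$. The algorithm takes $O(k+k\log n/\log\alpha)$ rounds. ∎

## 5. The lower bound in terms of $\Delta$

**Proposition 6.** Let $m\ge2$ and $b\ge2m$ be integers. There is a graph with maximum degree $b^{O(m)}$ and $b^{O(m^3)}$ vertices on which every $(2m^2-2)$-round algorithm for fractional MDS has ratio at least $b/(12m^2)$. The same holds for a 0/1 packing LP.

As in [11], we prescribe the degrees between types of vertices and then pass to a high-girth lift. The new ingredient is the degree table.

The graph has elements and $m$ families of sets. Within a family, the types become recognizable one at a time, over $2m$ rounds. The last element type recognized through one family starts the same process in the next. The delays of the families add up to about $2m^2$, while the degrees stay $b^{O(m)}$.

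### 5.1 The degree table

The *mass* of a type is its number of vertices divided by the total number of elements.

**Elements.** Put $T=m^2$. The element types are $E_0,\dots,E_T$. Type $E_t$ has mass $\mu_t=\tau_t-\tau_{t+1}$, where $\tau_0=1$, $\tau_t=0$ for $t>T$, and
$$\tau_{pm+i}=(m+1-i)\,b^{-p-1}\qquad(0\le p<m,\ 1\le i\le m).$$
In particular $\tau_{pm}=b^{-p}$. Since $b\ge2m$,
$$\tfrac12b^{-p}\le\mu_{pm}\le b^{-p}\quad(0\le p\le m),\qquad\mu_{pm+i}=b^{-p-1}\quad(0\le p<m,\ 1\le i<m).\tag{2}$$

**Sets.** For $0\le p<m$, family $p$ has the types $S_{p,0},\dots,S_{p,m}$. Define
$$f_{-1}=1,\qquad f_j=b^{-j}\ \ (0\le j<m),\qquad f_m=f_{m+1}=0,$$
and put $a_j=f_j-f_{j+1}$ for $0\le j\le m$. Type $S_{p,j}$ has mass
$$\nu_{p,j}=b^p\bigl(\mu_{pm+j}f_{j-1}+\tau_{pm+j+2}\,a_j\bigr).\tag{3}$$

**Edges.** Of the edges from an element of type $E_t$ to family $p$, a fraction $A_p(t,j)$ goes to $S_{p,j}$. Writing $i=t-pm$, we set
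$$A_p(t,j)=\begin{cases}\nu_{p,j}&\text{if }i<0,\\ f_{j-1}&\text{if }i=j,\\ a_j&\text{if }i\ge j+2,\\ 0&\text{otherwise.}\end{cases}\tag{4}$$

**Lemma 7.** The following hold.

1. $\sum_jA_p(t,j)=1$, $\ \sum_j\nu_{p,j}=1$, and $\sum_t\mu_tA_p(t,j)=\nu_{p,j}$.
2. $\frac12b^{-j}\le\nu_{p,j}\le2b^{-j}$.
3. There is an integer $Q=b^{O(m)}$, divisible by $b^{2m+4}$, such that all the numbers $QA_p(t,j)$, $\ Q\mu_tA_p(t,j)/\nu_{p,j}$, $\ Q\mu_t$ and $Q\nu_{p,j}$ are integers.

*Proof.* (1) For $i=0$ and $i=1$, row $t$ has a single nonzero entry, equal to 1. For $2\le i\le m$ its sum is $a_0+\dots+a_{i-2}+f_{i-1}=1$. For $i>m$ its sum is $a_0+\dots+a_{m-1}=1$.

By (3), the vector $(\nu_{p,j})_j$ is the $\mu$-weighted average of the rows with $t\ge pm$, so it sums to 1. The rows with $t<pm$ equal this vector. It is therefore also the $\mu$-weighted average of all rows.

(2) The first term of (3), together with (2), gives the lower bound. The upper bound for $j=0$ follows from part 1. For $j\ge1$, the first term of (3) contributes at most $b^{-j}$. The second contributes at most $(m/b)b^{-j}$, since $\tau_{pm+j+2}\le mb^{-p-1}$ and $a_j\le b^{-j}$.

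(3) For $0\le i\le m+1$, the number $b^p\tau_{pm+i}$ lies in $b^{-2}\mathbb Z$, and it is the same for all $p\le m-2$. Since $a_m=0$, only these values of $\tau$ contribute to (3).

It follows that $w_{p,j}=b^{j+3}\nu_{p,j}$ is an integer taking at most $2(m+1)$ distinct values. By part 2, it is positive and at most $2b^3$. Put
$$Q=b^{2m+4}\cdot\operatorname{lcm}_{p,j}(w_{p,j})=b^{O(m)}.$$
Since $\mu_t\in b^{-m-1}\mathbb Z$ and $A_p(t,j),\nu_{p,j}\in b^{-m-3}\mathbb Z$, all the stated numbers are integers. ∎

### 5.2 The graph

We prescribe the following degrees.

- An element of type $E_t$ has $QA_p(t,j)$ neighbours of type $S_{p,j}$.
- A set of type $S_{p,j}$ has $Q\mu_tA_p(t,j)/\nu_{p,j}$ neighbours of type $E_t$.
- There is one more type, the *hubs*, of mass $Q^{-2}$. Every set and every element of type $E_0$ has one hub neighbour. Every hub has $Q^2\nu_{p,j}$ neighbours of type $S_{p,j}$ and $Q^2\mu_0$ neighbours of type $E_0$.

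There are no other edges. By Lemma 7, each family forms a $Q$-regular bipartite graph with the elements. The maximum degree is at most $(m+1)Q^2=b^{O(m)}$.

For each pair of types, the edge counts from the two sides agree. Pairing half-edges therefore gives a loopless multigraph $K$ with these degrees and with $Q^2$ elements.

To remove short cycles, use Fact 2 to take an $|E(K)|$-regular graph $\Gamma$ of girth greater than $4m^2$, properly edge-coloured by the edges of $K$. Define $G$ on $V(K)\times V(\Gamma)$. Join $(u,\gamma)$ to $(v,\gamma')$ whenever $\gamma\gamma'$ is an edge of $\Gamma$ whose colour is an edge $uv$ of $K$.

The graph $G$ has the same masses and degrees as $K$. A cycle in $G$ projects to a non-backtracking closed walk in $\Gamma$, so $G$ has girth greater than $4m^2$. It has $b^{O(m^3)}$ vertices.

### 5.3 Types are recognized one at a time

Give $E_t$ *rank* $2t$, and give $S_{p,j}$ rank $2(pm+j)+1$. For $\rho\ge0$, let $\mathcal P_\rho$ be the following partition of the types.

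- The hubs form one class.
- Every type of rank less than $\rho$ is *exposed* and forms its own class.
- The unexposed element types form one class.
- In each family, the unexposed set types form one class.

Each partition refines the previous one.

**Lemma 8.** Let $\rho\le2m^2-1$. Vertices whose types lie in the same class of $\mathcal P_\rho$ have isomorphic $\rho$-balls.

*Proof.* We first show, for every $\rho\ge0$:

$(*)$ Types in the same class of $\mathcal P_{\rho+1}$ have equally many neighbours in each class of $\mathcal P_\rho$.

Two distinct types in the same class of $\mathcal P_{\rho+1}$ have rank at least $\rho+1$. Types exposed in $\mathcal P_\rho$ have rank at most $\rho-1$. Element ranks are even and set ranks are odd, so the rank difference between such an element type and such a set type is at least 3.

Suppose the two types are element types, and let $E_t$ be either one. It has no hub neighbour, since $t\ge1$. For an exposed $S_{p,j}$, the rank difference gives $t-pm\ge j+2$. By (4), the number of neighbours of type $S_{p,j}$ is $Qa_j$, which does not depend on $t$. The total number of neighbours in family $p$ is $Q$, so the numbers in its unexposed class agree as well.

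Suppose the two types are set types of family $p$, and let $S_{p,j}$ be either one. It has one hub neighbour. For an exposed $E_t$, the rank difference gives $t-pm\le j-1$. By (4), the number of neighbours of type $E_t$ is $Q\mu_t$ if $t<pm$, and 0 otherwise. This does not depend on $j$. The total number of element neighbours is $Q$, so the numbers in the unexposed class agree as well. This proves $(*)$.

The two $\rho$-balls are trees. Match them level by level, maintaining that matched vertices at depth $d$ lie in the same class of $\mathcal P_{\rho-d}$. For $d<\rho$, by $(*)$ two matched vertices have equally many neighbours in each class of $\mathcal P_{\rho-d-1}$. Their parents, if any, lie in a common class of that partition. So their children can be matched class by class. ∎

The types $S_{m-1,m-1}$ and $S_{m-1,m}$ have ranks $2m^2-1$ and $2m^2+1$. They therefore lie in the same class of $\mathcal P_{2m^2-1}$.

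### 5.4 Proof of Proposition 6

All costs below are divided by the number of elements.

**The optimum.** Give weight 1 to the hubs. This dominates the hubs, the sets and $E_0$. For $1\le j\le m$, give weight $1/(Qf_{j-1})$ to every set of type $S_{p,j}$. By (4), this dominates $E_{pm+j}$. By Lemma 7(2),
$$\mathrm{OPT}\le\frac1{Q^2}+\sum_{p=0}^{m-1}\sum_{j=1}^m\frac{\nu_{p,j}}{Qf_{j-1}}\le\frac1{Q^2}+\frac{2m^2}{bQ}\le\frac{3m^2}{bQ}.\tag{5}$$

**A $(2m^2-2)$-round algorithm.** By Lemmas 1 and 8, the expected output $x(\cdot)$ depends only on the type, and
$$x(S_{m-1,m})=x(S_{m-1,m-1}).\tag{6}$$
Feasibility at an element of type $E_T$ gives
$$\tfrac12\le x(E_T)+Q\sum_{p,j}A_p(T,j)\,x(S_{p,j}).$$

For $p<m-1$, the row $A_p(T,\cdot)$ is $(a_0,\dots,a_{m-2},a_{m-1},0)$. For $p=m-1$ it is $(a_0,\dots,a_{m-2},0,a_{m-1})$, since $f_{m-1}=a_{m-1}$. By (6), we may replace $A_p(T,j)$ by $a_j$ throughout.

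Now $a_j\le b^{-j}\le2\nu_{p,j}$ and $Q\mu_T\ge1$. Hence
$$\tfrac12\le2Q\Bigl(\mu_Tx(E_T)+\sum_{p,j}\nu_{p,j}\,x(S_{p,j})\Bigr).$$
The expression in parentheses is at most the expected cost. So the expected cost is at least $1/(4Q)$, and by (5) the ratio is at least $b/(12m^2)$.

**Packing.** Make two changes to the construction.

- Set $\tau_{T+1}=mb^{-m-1}$. This adds a type $E_{T+1}$ with $\mu_{T+1}\le\mu_T$.
- Omit the edges between hubs and sets, and regard the hubs as sets.

The bounds (2), Lemmas 7 and 8, and their proofs hold unchanged. Consider the LP that maximizes the total weight of the elements, subject to each set containing weight at most 1.

We have $A_p(T+1,j)=a_j\le2\nu_{p,j}$ for all $p$ and $j$. So every set contains at most $2Q\mu_{T+1}$ elements of type $E_{T+1}$. Giving each of these elements weight $1/(2Q\mu_{T+1})$ shows that $\mathrm{OPT}\ge1/(2Q)$.

The weights used in (5) fractionally cover $E_0,\dots,E_T$. By weak duality, every feasible packing puts total weight at most $3m^2/(bQ)$ on these types.

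By Lemmas 1 and 8, the algorithm gives elements of types $E_T$ and $E_{T+1}$ the same expected weight. Since $\mu_{T+1}\le\mu_T$, its expected value is at most $6m^2/(bQ)$. The ratio is at least $b/(12m^2)$. ∎

### 5.5 Proof of Theorem 2

Let $C\ge1$ be a constant such that the degree in Proposition 6 is less than $b^{Cm}$. Put
$$b=\lceil\alpha\log^4\Delta\rceil,\qquad m=\left\lfloor\frac{\log\Delta}{C\log b}\right\rfloor.$$
For large $\Delta$ and $\alpha\le\Delta^c$ with $c$ small, we have $2\le m\le\log\Delta$ and $b\ge2m$. The graph has maximum degree less than $\Delta$ and $b^{O(m^3)}=\exp(O(\log^3\Delta))$ vertices.

The integral domination number is at most $1+\ln(\Delta+1)$ times the fractional one [13]. So for each problem in the theorem, integral or fractional, every $(2m^2-2)$-round algorithm has ratio at least
$$\frac{b}{12m^2(1+\ln(\Delta+1))}>\alpha.$$
Since $m=\Theta(\log\Delta/\log(\alpha\log\Delta))$, the theorem follows. ∎

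## 6. What remains open

For constant-ratio fractional MDS and $O(\log\Delta)$-ratio MDS, a factor $(\log\log\Delta)^2$ remains between Theorem 2 and the algorithm of [10]. Our elements lie in many sets, so the constructions do not apply to vertex cover or to matching in graphs. The dependence on $n$ for those problems remains open (see [8]).
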